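\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bs}{\mathbf s}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[The stochastic heat flow in random-bond models]{The critical stochastic heat flow in three-dimensional random-bond Ising and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

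\begin{document}

\begin{abstract}
We study the two-point function of the Ising, Potts and random-cluster models on $\Z^3$ at any temperature above the critical one, with couplings perturbed by IID disorder of strength $\lambda$. We find a length $L_\lambda=\exp((c+o(1))\lambda^{-2})$, with $c$ explicit, at which the two-point function converges as $\lambda\to0$ to the critical two-dimensional stochastic heat flow (SHF). The same holds for the Green's function of the three-dimensional Anderson model below its spectrum. These models have no time direction and satisfy no flow identity. The proof expands the replica moments around the annealed model and identifies the limit through Tsai's moment axioms. The convergence is that of finite-dimensional distributions.
\end{abstract}

\maketitle

\section{Introduction}

Above the critical temperature, the correlation between two distant spins of a ferromagnet on $\Z^d$ is carried by a thin cluster that joins them. Ornstein--Zernike theory describes this cluster as a directed random walk with $d-1$ transverse dimensions \cite{CIV03,CIV08}. When the couplings are random, one expects the cluster to behave like a directed polymer in a random environment. This heuristic goes back to \cite{HH85}, where directed polymers were introduced as a model of domain walls in the random-bond Ising model.

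For $d=3$ the polymer has two transverse dimensions, which is the marginal case. Weak disorder is then felt only at exponentially large distances. At those distances the polymer partition function converges to the \textit{critical two-dimensional stochastic heat flow} \cite{CSZ23,Ts24}, a one-parameter family SHF$(\theta)$ of random measures $(\mathscr Z^\theta_{s,t})_{s<t}$ on $\R^2\times\R^2$. The problem we consider is whether the ferromagnet itself has this scaling limit. We prove that it does, throughout the high-temperature phase.

Write $x=(x_1,x^\perp)\in\Z\times\Z^2$, and call $x_1$ the \textit{level} of $x$. Fix $q\ge1$. Given edge weights $v_e\ge0$, the random-cluster measure gives a configuration $\eta$ of open edges a weight $q^{\#\text{clusters}}\prod_ev_e^{\eta_e}$; see \cite{Gri06}. Let $v_c(q)$ be the critical value for constant weights on $\Z^3$.

\begin{ass}\label{ass}
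The variables $\omega_e$ are IID and bounded, with mean $0$ and variance $1$. The function $w$ is positive and $C^1$ near the origin, with $w(0)<v_c(q)$ and $w'(0)\neq0$.
\end{ass}

For a uniformly small field $\zeta=(\zeta_e)$, let $\phi_\zeta$ be the unique infinite-volume measure with weights $w(\zeta_e)$. Define the \textbf{two-point function}
$$G_\zeta(a,b):=\phi_\zeta(a\leftrightarrow b).$$
We are interested in $\zeta=\lambda\omega$. If $q=2$ and $w(\zeta)=e^{2(J+\zeta)}-1$, then $G_{\lambda\omega}$ is the quenched spin-spin correlation of the Ising model with couplings $J+\lambda\omega_e$. For other integers $q\geq 2$ and $w(\zeta)=e^{J+\zeta}-1$, it is a constant multiple of the truncated Potts correlation.

The Ornstein--Zernike asymptotics of the pure model define constants $\tau,\chi,\Psi>0$ through
\begin{equation}\label{oz}
G_0(0,(n,y))=(1+o(1))\,\Psi\,e^{-\tau n}\,\frac{e^{-|y|^2/2\chi n}}{2\pi\chi n},\qquad |y|=O(\sqrt n).
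\end{equation}
Let $\bar\tau_\lambda:=-\lim_nn^{-1}\log\E[G_{\lambda\omega}(0,ne_1)]$ be the annealed inverse correlation length. For $N>0$ and $s<t$, put $m=\lfloor Ns\rfloor$ and $n=\lfloor Nt\rfloor$, and define a random measure on $\R^4$ by
\begin{equation}\label{Z}
Z^{\lambda,N}_{s,t}:=\frac{e^{\bar\tau_\lambda(n-m)}}{\Psi\chi N}\sum_{y,y'\in\Z^2}G_{\lambda\omega}\big((m,y),(n,y')\big)\,\delta_{(y,y')/\sqrt{\chi N}}.
\end{equation}

\begin{thm}\label{mr}
Under Assumption \ref{ass}, there are a constant $\sigma>0$ and lengths $L_\lambda$ with
\begin{equation}\label{L}
\lim_{\lambda\to0}\lambda^2\log L_\lambda=\frac{4\pi\chi}{\sigma^2}
\end{equation}
such that the following holds. Let $\lambda\downarrow0$ and $N/L_\lambda\to e^\theta$, where $\theta\in\R$. Then for any finitely many pairs $s_j<t_j$,
$$\big(Z^{\lambda,N}_{s_j,t_j}\big)_j\stackrel{(d)}{\longrightarrow}\big(\mathscr Z^\theta_{s_j,t_j}\big)_j$$
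in the vague topology, where $\mathscr Z^\theta$ is SHF$(\theta)$ in the parametrization of \cite{Ts24}.
\end{thm}

The constant $\sigma$ is a thermodynamic quantity of the pure model. Let $\tau(t_1,t_2,t_3)$ be the inverse correlation length in direction $e_1$ when $\zeta_e=t_i$ on all edges parallel to $e_i$. Then
\begin{equation}\label{sigma}
\sigma^2=\sum_i\sigma_i^2,\qquad\sigma_i:=-\partial_{t_i}\tau(0).
\end{equation}
The length $L_\lambda$ depends on the law of $\omega$, and is given by \eqref{Ldef} below. The existence of $\bar\tau_\lambda$ and of the derivatives in \eqref{sigma} is part of the proof.

\subsection{Other models and earlier work}

The argument uses only the structure isolated in Definition \ref{rk}. As a second example, let $\omega$ be indexed by the sites of $\Z^3$, fix $M>0$, and let
$$G_\zeta:=(-\Delta+M^2+\zeta)^{-1},\qquad\Delta f(x):=\sum_{y\sim x}(f(y)-f(x)).$$
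This is the Green's function of the Anderson model below its spectrum. It is also the partition function of an undirected, or ``stretched,'' polymer. Here $\cosh\tau=1+M^2/2$, $\chi=1/\sinh\tau$ and $\Psi=1/(2\sinh\tau)$.

\begin{thm}\label{mr2}
For $\omega$ as in Assumption \ref{ass}, the conclusion of Theorem \ref{mr} holds for this Green's function, with $\lambda^2\log L_\lambda\to16\pi\sinh\tau$.
\end{thm}

We now compare with what was known. For stretched polymers at weak disorder, the quenched and annealed decay rates agree in $d\ge4$ \cite{Flu08,Zyg09,IV12} and differ in $d=2,3$ \cite{Zyg13}. The latter result shows that disorder matters in $d=3$, but gives no scaling limit. The closest limit theorem for an undirected model is that of \cite{QRV22}, where the planar heat equation with a static Wick-ordered white noise is shown to have KPZ-equation fluctuations. That problem is subcritical, and Wick ordering removes the interaction of the path with itself.

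Convergence to the SHF was proved for lattice directed polymers in \cite{CSZ23}, for the spatially mollified stochastic heat equation in \cite{Ts24}, and for continuous-time polymers in \cite{Sur26}. The recent universality theorem of \cite{DHP26} treats a class of directed linear flows, including polymers with spatially correlated weights. For time-correlated potentials, \cite{Kot24} obtains Gaussian fluctuations below the critical strength. All of these models are directed. To our knowledge, Theorems \ref{mr} and \ref{mr2} are the first results in which the SHF arises from a lattice spin system or from a static random operator.

Our results have some limitations. We treat only a coordinate direction and bounded disorder. We do not prove tightness as a process in $(s,t)$. We also evaluate $\log L_\lambda$ in closed form only to leading order.

\subsection{Method of proof}

The strategy comes from Parekh's work \cite{Par25} on one-dimensional polymers with space-time correlations. There the replica moments are expanded in the disorder, conditionally on the paths. The diagonal terms renormalize the model, the off-diagonal pair terms produce the limiting interaction, and the remaining terms vanish. A moment characterization then identifies the limit, with no need for a martingale or a stochastic PDE.

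In \cite{Par25} the disorder is polynomially small in $N$, so a Taylor expansion of order four is enough. Here $\lambda^2\asymp1/\log N$, and both kinds of terms must be summed to all orders. We first write $G_\zeta$ in terms of a renewal kernel that sees only the disorder between its endpoints. This kernel is signed, but its mean absorbs the diagonal terms exactly. We then cut the replicas at their common renewal levels and sum the pair terms in Fourier space. That summation follows the resolvent analysis of the two-dimensional delta-Bose gas in \cite{AGHH,DFT94,DR04,GQT21}.

\medskip\noindent\textbf{Outline.} Section 2 constructs the renewal kernel. Section 3 treats first moments and identifies the constants. Section 4 expands the higher moments, and Section 5 computes their limits. Section 6 checks the axioms of \cite{Ts24}. The constants $c,C>0$ may change from line to line.

\section{Renewal kernel and cluster expansion}

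An edge $\{x,x+e_i\}$ is said to have \textit{type} $i$ and level $x_1$. In the Anderson model the index $e$ is a site, and there is a single type. We write $\partial_e=\partial/\partial\zeta_e$ and $\|\zeta\|=\sup_e|\zeta_e|$.

\begin{defn}\label{rk}
A \textit{renewal kernel} is a family of real numbers $k_\zeta(x,y)$, defined for $y_1>x_1$ and $\|\zeta\|\le\e_0$, with the following properties.
\begin{enumerate}
\item It is covariant under translations and under the lattice symmetries that fix $e_1$. Moreover $k_\zeta(x,y)$ depends only on those $\zeta_e$ with level in $[x_1,y_1)$.
\item Both $k_\zeta(x,y)$ and $\partial_ek_\zeta(x,y)$ are continuous in $\zeta$ for the product topology, and
$$|k_\zeta(x,y)|\le Ce^{-c|y-x|},\qquad|\partial_ek_\zeta(x,y)|\le Ce^{-c|y-x|-c|e-x|}.$$
\item $k_0(x):=k_0(0,x)$ is a probability distribution whose support generates the group $\Z^3$.
\item The kernel $K_\zeta:=\sum_{j\ge0}k_\zeta^{*j}$ is nonnegative.
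\end{enumerate}
\end{defn}

\begin{prop}\label{rep}
Each of the two models has a renewal kernel with the following property. There are finite nonzero measures $\rho_L,\rho_R$ on a countable set of ``pieces'' $\gamma$. Each piece has a size $|\gamma|$, which has an exponential moment under both measures, and a displacement $X(\gamma)\in\Z^3$ with $|X(\gamma)|\le|\gamma|$. For $\ell:=b_1-a_1$ and $|b^\perp-a^\perp|\le\delta_0\ell$,
\begin{equation}\label{comp}
e^{\tau\ell}G_\zeta(a,b)=\sum_{\gamma_L,\gamma_R}\rho_L(\gamma_L)\rho_R(\gamma_R)\,e^{O(\|\zeta\|(1+|\gamma_L|+|\gamma_R|))}K_\zeta\big(a+X(\gamma_L),b-X(\gamma_R)\big)+O(e^{-c\ell}).
\end{equation}
Here $\delta_0>0$, and the implied constants are uniform over $a,b$ and $\|\zeta\|\le\e_0$.
\end{prop}

For the random-cluster model we use three known facts about constant weights $v<v_c(q)$. First, under the wired measure on a box of radius $R$, the center is connected to the boundary with probability at most $Ce^{-cR}$ \cite{DRT19}. Second, the number of edges $|C_0|$ in the cluster of the origin has an exponential tail \cite{Hut20}. The third fact is the renewal form of Ornstein--Zernike theory, due to \cite{CIV08} and \cite[Section 4]{OV18}. We state it in the form used, for $\Z^2$, in \cite[Theorem 2.1]{IOVW}.

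In this statement a piece is a finite connected subgraph $\gamma$ with marked vertices $0$ and $X(\gamma)$, and $|\gamma|$ is its number of edges. Concatenation $\circ$ attaches each piece at the second marked vertex of the previous one.

\begin{thm}[\cite{CIV08,OV18}]\label{OZ}
There are a cone $\mathcal Y=\{|x^\perp|\le Cx_1\}$, a number $\delta_0>0$, finite measures $\rho_L,\rho_R$ and a probability measure $\rho$ on pieces, such that:
\begin{enumerate}
\item[(i)] $\gamma\subset X(\gamma)-\mathcal Y$ under $\rho_L$, and $\gamma\subset\mathcal Y$ under $\rho_R$. Under $\rho$ both inclusions hold and $X\ne0$. Under all three measures, $|X|$ has an exponential tail.
\item[(ii)] $\rho$ is invariant under the lattice symmetries that fix $e_1$, and the support of $X$ under $\rho$ generates $\Z^3$.
\item[(iii)] For $|x^\perp|\le\delta_0x_1$ and bounded $f$, writing $\Gamma=\gamma_L\circ\gamma_1\circ\dots\circ\gamma_j\circ\gamma_R$,
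$$\Big|e^{\tau x_1}\phi_0\big(f(C_0)\ind_{0\leftrightarrow x}\big)-\sum_{j\ge0}\ \sum_{X(\Gamma)=x}f(\Gamma)\rho_L(\gamma_L)\rho_R(\gamma_R)\prod_{i=1}^j\rho(\gamma_i)\Big|\le C\|f\|_\infty e^{-cx_1}.$$
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Proposition \ref{rep}]
Steps 1--4 concern the random-cluster model, and Step 5 the Anderson model. We decrease $\e_0$ whenever necessary. In particular, all weights are at most some $v_+<v_c(q)$.

\step{Step 1. The weight of a cluster.} Suppose two families of weights in $[0,v_+]$ agree within distance $R$ of an edge $e$. Then the corresponding probabilities that $e$ is open differ by at most $Ce^{-cR}$. Indeed, both lie between the free and wired probabilities in a box around $e$. By the standard monotone coupling, those two differ by at most the wired probability that $e$ is connected to the boundary. This is at most its value for the constant weight $v_+$.

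For a finite connected graph $\Gamma$, set
$$H(\Gamma;\zeta):=\log\frac{\phi_\zeta(\Gamma\text{ is a cluster})}{\phi_0(\Gamma\text{ is a cluster})},\qquad H(\emptyset;\zeta):=0.$$
Let $\phi^\Gamma_\zeta$ be the measure in which all edges touching $\Gamma$ are given weight zero. Then
$$\partial_eH(\Gamma;\zeta)=\frac{w'(\zeta_e)}{w(\zeta_e)}\big(\ind_{e\in\Gamma}+\phi_\zeta^\Gamma(\eta_e)-\phi_\zeta(\eta_e)\big).$$
Hence $H$ and $\partial_eH$ are continuous in the product topology. If $(\Gamma,\zeta)$ and $(\Gamma',\zeta')$ agree within distance $R\geq1$ of $e$, then
\begin{equation}\label{loc}
|\partial_eH(\Gamma;\zeta)-\partial_eH(\Gamma';\zeta')|\le Ce^{-cR}.
\end{equation}
Taking $\Gamma'=\emptyset$ gives
\begin{equation}\label{dec}
|\partial_eH(\Gamma;\zeta)|\le Ce^{-c\,d(e,\Gamma)},\qquad|H(\Gamma;\zeta)|\le C\|\zeta\|(1+|\Gamma|).
\end{equation}

\step{Step 2. Sizes of the pieces.} We show that $|\gamma|$ has an exponential tail under $\rho$. Apply (iii) with $f=\ind_{\{|C_0|\ge V\}}$. Keep only the terms with $j=l+1$, with two fixed boundary pieces, and with $|\gamma_1|\ge V$ and $|X(\gamma_1)|\le\delta_0l/4$. Require also that the other $l$ pieces have total displacement $x$ with $x_1\le Cl$ and $|x^\perp|\le\delta_0l/4$. By symmetry and the law of large numbers, this last event has probability at least $1/2$ for large $l$. The displacement $X(\Gamma)$ takes $O(l^3)$ values, all allowed in (iii). Therefore
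$$\rho(|\gamma|\ge V)\le Ce^{-cl}+Cl^3\big(e^{Cl-cV}+e^{-cl}\big).$$
Take $l$ to be a small multiple of $V$. The same argument applies to $\rho_L$ and $\rho_R$.

\step{Step 3. Inserting the disorder.} We have $G_\zeta(a,b)=\phi_0(e^{H(C_a;\zeta)}\ind_{a\leftrightarrow b})$. Apply (iii) to $f=e^H\ind_{\{|\Gamma|\le C_1\ell\}}$. If $C_1$ is large, graphs with more than $C_1\ell$ edges contribute $O(e^{-\ell})$ to either side. This follows from \eqref{dec}, the tail of $|C_0|$, Step 2, and the fact that $j\le\ell$. For small $\e_0$, it follows that $e^{\tau\ell}G_\zeta(a,b)$ equals the sum in (iii) with $f=e^H$, up to $O(e^{-c\ell})$.

If $\Gamma'=x+\gamma_1\circ\dots\circ\gamma_j$ runs from $x$ to $y$, let $H^\circ(\Gamma')$ be the value of $H(\Gamma';\cdot)$ at the field that equals $\zeta$ on the levels $[x_1,y_1)$ and vanishes elsewhere. Put $H^\circ=0$ if $j=0$. Define
\begin{equation}\label{K}
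K_\zeta(x,y):=\sum_{j\ge0}\ \sum_{\Gamma':\,x\to y}e^{H^\circ(\Gamma')}\prod_{i=1}^j\rho(\gamma_i)\ \ge0.
\end{equation}
Let $\Gamma$ be $\Gamma'$ with the two boundary pieces attached. Let $R_e$ be the distance from $e$ to the complement of the slab $[x_1,y_1)$. By \eqref{loc}, \eqref{dec} and a geometric mean,
$$|\partial_e(H(\Gamma)-H^\circ(\Gamma'))|\le Ce^{-cR_e-c\,d(e,\Gamma)}.$$
By (i), $\Gamma'$ has $O((1+R)^2)$ vertices on a level at distance $R$ from either end. Summing over $e$ gives $|H(\Gamma)-H^\circ(\Gamma')|\le C\|\zeta\|(1+|\gamma_L|+|\gamma_R|)$. This proves \eqref{comp}.

\step{Step 4. Constructing $k_\zeta$.} Fix a concatenation $\Gamma'$ of $n$ pieces starting at $x$. Let $\Gamma_{ij}$ consist of the pieces $i+1,\dots,j$, and write $H_{ij}=H^\circ(\Gamma_{ij})$, with $H_{ij}=0$ for $j\le i$. Set
$$\fh_{ij}:=H_{ij}-H_{i+1,j}-H_{i,j-1}+H_{i+1,j-1},\qquad\text{so that}\qquad H_{0n}=\sum_{0\le i<j\le n}\fh_{ij}.$$
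Any edge is at least $(j-i)/2-2$ levels away from the slab of piece $i+1$ or from that of piece $j$. Pair the four terms accordingly, and apply \eqref{loc} and \eqref{dec}. This gives a constant $c_*>0$ such that
\begin{equation}\label{h}
|\partial_e\fh_{ij}|\le Ce^{-2c_*(j-i)-c_*d(e,\Gamma_{ij})},\qquad|\fh_{ij}|\le C\|\zeta\|\,|\Gamma_{ij}|\,e^{-2c_*(j-i)}.
\end{equation}
Say that $(i,j)$ \textit{covers} the junctions $i+1,\dots,j-1$. Define
$$\mathfrak b(\Gamma'):=\prod_{i=1}^ne^{\fh_{i-1,i}}\sum_{\mathcal J}\prod_{(i,j)\in\mathcal J}(e^{\fh_{ij}}-1),$$
where $\mathcal J$ runs over the sets of pairs with $j-i\ge2$ that together cover all $n-1$ junctions. Let $k_\zeta(x,y)$ be the sum of $\mathfrak b(\Gamma')\prod_i\rho(\gamma_i)$ over all $n\ge1$ and all concatenations from $x$ to $y$.

In \eqref{K}, write $e^{\fh_{ij}}=1+(e^{\fh_{ij}}-1)$ for $j-i\ge2$, expand, and cut at the uncovered junctions. This gives $K_\zeta=\sum_jk_\zeta^{*j}$. Properties (1) and (4) are now clear. At $\zeta=0$ only $n=1$ contributes, so $k_0$ is the law of $X$ under $\rho$, which gives (3).

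For (2), a covering set satisfies $\sum(j-i-1)\ge n-1$. We may thus extract a factor $e^{-c_*(n-1)}$ at the cost of multiplying each $|e^{\fh_{ij}}-1|$ by $u=e^{c_*(j-i-1)}$. Using $1+u|e^{t}-1|\le e^{u|t|}$ for $u\ge1$, together with \eqref{h}, we get
$$|\mathfrak b(\Gamma')|\le Ce^{-c_*n+C\e_0|\Gamma'|},\qquad|\partial_e\mathfrak b(\Gamma')|\le Cn\,e^{-c_*n+C\e_0|\Gamma'|-c_*d(e,\Gamma')}.$$
Now $|y-x|\le|\Gamma'|$ and $d(e,\Gamma')\ge|e-x|-|\Gamma'|$. By Step 2 we can choose $\e_0$ and $c$ so small that $\sum_\gamma\rho(\gamma)e^{(C\e_0+2c)|\gamma|}\le e^{c_*/2}$. Summing over $\Gamma'$ proves (2).

\step{Step 5. The Anderson model.} Let $u=6+M^2$. Let $P$ be the law of the walk that takes the steps $\pm e_1$ with probabilities $e^{\pm\tau}/u$, and each other unit step with probability $1/u$. Then
$$e^{\tau\ell}G_\zeta(a,b)=u^{-1}\sum_{\text{paths }x(\cdot):\,a\to b}P(x(\cdot))\prod_i(1+\zeta_{x(i)}/u)^{-1}.$$
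Call $j\in(a_1,b_1]$ a \textit{cut} if the path passes between the levels $j-1$ and $j$ exactly once. Split the path on its arrival at each cut. This produces an initial piece, a sequence of irreducible bridges, and a final piece. Let $k_\zeta(x,y)$ be the total weight of the irreducible bridges from $x$ to $y$, omitting the factor at the last vertex. Then $k_0$ is the law of the displacement between two regeneration times of the walk, and it charges $e_1$, $e_1+e_2$ and $e_1+e_3$.

The first regeneration time of a nearest-neighbor walk with drift has an exponential tail. So the $n$-step paths that have no cut, and end at a level no lower than their starting level, have total probability at most $Ce^{-cn}$. This gives exponential moments for the lengths of all three kinds of pieces. It also shows that paths from $a$ to $b$ with no cut contribute $O(e^{-c\ell})$. Properties (1)--(4) and \eqref{comp} follow, since each visit changes the weight by a factor $e^{O(\|\zeta\|)}$.
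\end{proof}

\section{Renormalization coefficient and first moments}

Let $c_1$ be half the constant $c$ in Definition \ref{rk}(2). For a function $\kappa$ on $\{x_1\ge1\}$, let $u=\sum_j\kappa^{*j}$ and $\hat u_n(\xi)=\sum_yu(n,y)e^{i\xi\cdot y}$, where $\xi\in[-\pi,\pi]^2$.

\begin{lem}\label{one}
There are $\delta_1,c,C>0$ such that the following holds whenever $\kappa$ is real, even in $x^\perp$, and $\sum_xe^{c_1|x|/2}|\kappa(x)-k_0(x)|$ is small enough. For $|\xi|>\delta_1$ we have $|\hat u_n(\xi)|\le Ce^{-cn}$. For $|\xi|\le\delta_1$,
$$|\hat u_n(\xi)-A(\xi)\Lambda(\xi)^n|\le Ce^{-cn},$$
where $A,\Lambda$ are real, even and analytic, and depend continuously on $\kappa$. If $\sum\kappa=1$ and $\mu_\kappa:=\sum x_1\kappa(x)$, then
$$A(\xi)=\mu_\kappa^{-1}+O(|\xi|^2),\qquad\Lambda(\xi)=1-\frac1{2\mu_\kappa}\sum_x\kappa(x)(\xi\cdot x^\perp)^2+O(|\xi|^4).$$
\end{lem}

\begin{proof}
We have $\sum_nz^n\hat u_n(\xi)=(1-\hat\kappa(z,\xi))^{-1}$, where $\hat\kappa(z,\xi)=\sum_x\kappa(x)z^{x_1}e^{i\xi\cdot x^\perp}$. By property (3), the only zero of $1-\hat k_0$ with $|z|\le1$ is $(1,0)$, and it is simple in $z$. By Rouch\'e's theorem, for $|\xi|\le\delta_1$ the function $1-\hat\kappa(\cdot,\xi)$ has exactly one zero $1/\Lambda(\xi)$ in a fixed disc of radius greater than one. This zero is real, by uniqueness. For $|\xi|>\delta_1$ there is no zero in a smaller such disc. The residue theorem and the implicit function theorem give the claims.
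\end{proof}

Define the renormalization coefficient $c_\lambda$ as the solution near zero of
$$\sum_x\E[k_{\lambda\omega}(0,x)]\,e^{-c_\lambda x_1}=1.$$
By property (2), $c_\lambda=O(\lambda)$. From now on we write
$$k(x,y):=e^{-c_\lambda(y_1-x_1)}k_{\lambda\omega}(x,y),\qquad K(x,y):=e^{-c_\lambda(y_1-x_1)}K_{\lambda\omega}(x,y).$$
For small $\lambda$ and all $\omega$,
\begin{equation}\label{close}
|k(x,y)-k_0(x,y)|\le C\lambda e^{-c_1|y-x|},\qquad|\partial_ek(x,y)|\le Ce^{-c_1|y-x|-c_1|e-x|}.
\end{equation}
Let $k_{m,n}$ and $K_{m,n}$ be the operators on $\ell^2(\Z^2)$ obtained by fixing the two levels. They depend only on the disorder in $[m,n)$. Hence $\E K$ is the function $u$ associated with $\kappa=\E k(0,\cdot)$, and $\hat u_n$ will refer to this $\kappa$ unless stated otherwise. Put
$$\mu_\lambda:=\sum_xx_1\kappa(x),\qquad\chi_\lambda:=\frac1{2\mu_\lambda}\sum_x|x^\perp|^2\kappa(x),\qquad\mu:=\mu_0.$$
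By symmetry $\Lambda(\xi)=1-\chi_\lambda|\xi|^2/2+O(|\xi|^4)$. In particular $|\hat u_n(\xi)|\le Ce^{-cn|\xi|^2}$ for all $\xi$.

\begin{lem}\label{const}
We have $\bar\tau_\lambda=\tau-c_\lambda$, $\chi=\chi_0$, and $\Psi=|\rho_L||\rho_R|/\mu$, where $|\rho_L|,|\rho_R|$ are the total masses. Moreover
\begin{equation}\label{sig2}
\sigma_i=\mu^{-1}\sum_x\ \sum_{e\text{ of type }i}\partial_ek_\zeta(0,x)\big|_{\zeta=0},\qquad\text{and}\qquad\sigma>0.
\end{equation}
\end{lem}

\begin{proof}
Fourier inversion in Lemma \ref{one} gives $u(n,y)\sim(2\pi\mu_\lambda\chi_\lambda n)^{-1}e^{-|y|^2/2\chi_\lambda n}$ for fixed $\lambda$ and $|y|=O(\sqrt n)$. It also gives $u(n,y)\le C/(1+n)$. Inserting this in \eqref{comp} proves the first three claims.

The same argument applies to a field that equals $t_i$ on type $i$. It shows that $\tau(t)=\tau-c(t)$, where $\sum_xk_\zeta(0,x)e^{-c(t)x_1}=1$. Differentiating gives the formula for $\sigma_i$.

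For the Anderson model $\sigma=d\tau/d(M^2)=1/(2\sinh\tau)$. For the random-cluster model we use a steepness inequality of the kind in \cite[Section 2.5]{Gri06}. Let $\zeta\equiv t$, $\phi=\phi_\zeta$ and $D=\{0\leftrightarrow ne_1\}$. Reveal the edges in a fixed order. Let $\pi_e$ and $\pi_e^D$ be the conditional probabilities that $e$ is open given the earlier edges, under $\phi$ and $\phi(\cdot|D)$. By the FKG inequality $\pi^D_e\ge\pi_e$, and $\pi_e$ is bounded away from $0$ and $1$. So the relative entropy of the two Bernoulli laws is at most $C(\pi_e^D-\pi_e)$. By the chain rule, and because $\pi_e$ is an increasing function,
$$-\log\phi(D)\le C\sum_e\phi(\pi_e^D-\pi_e\,|\,D)\le C\sum_e\big(\phi(\eta_e|D)-\phi(\eta_e)\big)=C\,\frac{w(t)}{w'(t)}\,\partial_t\log\phi(D).$$
Integrating gives $\tau(t,t,t)\le\tau e^{-c|t|}$ for small $t$ with the sign of $w'(0)$. Hence $\sum_i\sigma_i\ne0$.
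\end{proof}

Let $\e:=(\chi_\lambda N)^{-1/2}$, and define the random measures
$$Y_{m,n}:=\mu_\lambda\e^2\sum_{y,y'}K_{m,n}(y,y')\,\delta_{(\e y,\e y')}.$$
Since $K\ge0$ and $\hat u_n(0)\le C$, uniformly in $m\le n$ and in the unit disc $B\subset\R^2$ we have
\begin{equation}\label{first}
\E Y_{m,n}(B\times\R^2)+\E Y_{m,n}(\R^2\times B)\le C.
\end{equation}
Let $f_0(n):=\sum_yk_0(n,y)$ be the law of the level increment at $\lambda=0$.

\begin{lem}\label{shift}
Fix $F\in C_c(\R^4)$ and $j\in\Z$. If $\lambda\to0$, $N\to\infty$ and $n-m\to\infty$, then $Y_{m,n+j}(F)-Y_{m,n}(F)$ and $Y_{m+j,n}(F)-Y_{m,n}(F)$ tend to zero in $L^1$.
\end{lem}

\begin{proof}
We treat the first difference, the second being symmetric. Fix $l>|j|$, let $n'=n-l$, and let $n''$ be $n$ or $n+j$. Splitting at the step that passes level $n'$ gives
$$K_{m,n''}=\sum_{i\le n'}K_{m,i}D_i,\qquad D_i:=\sum_{n'<i'\le n''}k_{i,i'}K_{i',n''}.$$
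By \eqref{close}, $D_i(y,y')$ differs from its value at $\lambda=0$ by at most $C_l\lambda e^{-c(n'-i)-c|y-y'|}$. At $\lambda=0$, $D_i$ is a convolution whose displacement vanishes after scaling by $\e$. Its mass is $\sum_{n'<i'\le n''}f_0(i'-i)\hat u_{n''-i'}(0)$. As $l\to\infty$, these masses converge in $\ell^1$, as functions of $n'-i$, to $\mu^{-1}\sum_{i'>n'}f_0(i'-i)$. With \eqref{first} we obtain
$$\lim_{l\to\infty}\limsup\ \E\Big|Y_{m,n''}(F)-\mu^{-1}\sum_{m\le i\le n'<i'}f_0(i'-i)\,Y_{m,i}(F)\Big|=0.$$
The subtracted term does not depend on $n''$.
\end{proof}

\section{Expanding the higher moments}

We need the limits of four moments, and a bound on a fifth for uniform integrability. Fix $1\le h\le5$ and consider the operator on $\ell^2((\Z^2)^5)$ given by
$$M_n:=\E[K_{0,n}^{\otimes h}]\otimes(\E K_{0,n})^{\otimes(5-h)}.$$
We always keep five replicas, so that the same definition of $L_\lambda$ serves for every $h$.

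A \textit{skeleton} is a finite sequence of points with increasing levels. Its weight is the product of $k$ over its steps. A \textit{block} $\bs$ of length $\ell\ge1$ consists of five skeletons from level $0$ to level $\ell$, such that no intermediate level is used by all five. Let $B_1,\dots,B_5$ be their weights, and let $|\bs|$ be the total length of their steps. For $I\subset\{1,\dots,5\}$, define the kernel
\begin{equation}\label{V}
V_I(z)(\mathbf y,\mathbf y'):=\sum_{\ell\ge1}z^\ell\sum_{\bs:\,\mathbf y\to\mathbf y'}\E\Big[\prod_{j\in I}(B_j-\E B_j)\Big]\prod_{j\notin I}\E B_j,
\end{equation}
where the inner sum is over blocks of length $\ell$ with the given endpoints. Note that $V_I=0$ if $|I|=1$.

Any five skeletons from level $0$ to level $n$ split uniquely into translated blocks, and these use independent disorder. So, as formal power series in $z$,
\begin{equation}\label{born}
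R:=\sum_nz^nM_n=(1-V_\emptyset-V)^{-1}=\sum_{j\ge0}R_0(VR_0)^j,\qquad V:=\sum_{I\subset\{1,\dots,h\},\ |I|\ge2}V_I.
\end{equation}
Here $R_0=(1-V_\emptyset)^{-1}=\sum_nz^n(\E K_{0,n})^{\otimes5}$ contains all of the diagonal terms. It is the Fourier multiplier $\sum_nz^n\prod_j\hat u_n(\xi_j)$. By Lemma \ref{one}, for $|z|\le1$ and $\xi\in[-\pi,\pi]^{10}$,
\begin{equation}\label{R0}
R_0(z,\xi)=\frac{\mu_\lambda^{-5}}{1-z+\chi_\lambda|\xi|^2/2}+O(1),\qquad|R_0(z,\xi)|\le\frac C{|1-z|+|\xi|^2}.
\end{equation}
Indeed, for small $\xi$ we have $R_0=\prod_jA(\xi_j)/(1-z\prod_j\Lambda(\xi_j))+O(1)$. Both denominators have modulus at least $c(|1-z|+|\xi|^2)$, and they differ by $O(|1-z||\xi|^2+|\xi|^4)$. Also, by dominated convergence, $R_0$ is jointly continuous in $(\lambda,z,\xi)$ at points with $\lambda=0$ and $\xi\ne0$.

\begin{lem}\label{tail}
Let $\bar k(x):=k_0(x)+\delta e^{-c_1|x|}$ for $x_1\geq1$, and let $\bar B_j$ be the weight of the $j$th skeleton computed with $\bar k$. If $\delta>0$ is small, then $\sum_\bs e^{\delta|\bs|}\prod_j\bar B_j<\infty$, where the sum is over all blocks with given starting points.
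\end{lem}

\begin{proof}
Apply Lemma \ref{one} to $\kappa=e^{\delta|x|}\bar k$, and put $U(z)=\sum_nz^n\hat u_n(0)^5$. The sum in question is the value at $z=1$ of the series $\Phi=1-1/U$. The function $(1-z\Lambda(0)^5)U(z)$ is analytic in a fixed disc of radius greater than one, and converges there as $\delta\to0$. Its limit is $(1-z)/(1-\Phi_0(z))$, where $\Phi_0$ is the generating function of the first common renewal at $\delta=0$. This limit equals $\mu^{-5}$ at $z=1$. It has no other zero in $|z|\le1$ either, since $|\Phi_0|\le1$ there. By Hurwitz's theorem, $\Phi$ is analytic in a disc of radius greater than one when $\delta$ is small.
\end{proof}

Fix such a $\delta<c_1$. Put $c'=\delta/12$ and $a(r):=e^{-c'|r|/8}$ for $r\in\Z^2$. A \textit{label} $b$ is either a \textit{pair} $\alpha=\{i<j\}\subset\{1,\dots,h\}$, or a \textit{couple} $(\alpha,\alpha')$ of two distinct pairs. Let $a_\alpha$ be multiplication by $a(y_j-y_i)$, and let $a_{(\alpha,\alpha')}=a_\alpha a_{\alpha'}$.

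For a pair $\alpha$ we use the coordinates $r=y_j-y_i$ and $\bar y=(y_i,(y_l)_{l\notin\alpha})$. The variables dual to $r$ and $\bar y$ are $\xi_j$ and $\bar\xi=(\xi_c,\xi')$, where $\xi_c=\xi_i+\xi_j$ and $\xi'=(\xi_l)_{l\notin\alpha}$. An operator that commutes with translations of $\bar y$ is a family of operators on $\ell^2(\Z^2)$ indexed by $\bar\xi$. We call these its \textit{fibers}.

\begin{lem}\label{W}
For small $\lambda$ and $|z|\le1$, we can write $V=\mu_\lambda^5\chi_\lambda\sum_ba_bW_b(z)a_b$, where each $W_b$ is a convergent power series without constant term. If $b$ is a couple, then $\|W_b\|\le C\lambda^3$. If $b$ is a pair, then $W_b$ has fibers $W(z,\bar\xi)$ that do not depend on $b$ or $h$, and
$$\|W(z,\bar\xi)\|\le C\lambda^2,\qquad\|W(z,\bar\xi)-W(1,0)\|\le C\lambda^2(|1-z|+|\bar\xi|).$$
Finally, $\lambda^{-2}W(1,0)$ converges in norm to an operator $W_0$, and $s_0:=\langle a,W_0a\rangle=\sigma^2/\chi$.
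\end{lem}

\begin{proof}
We first bound the terms of \eqref{V}, then treat the two kinds of labels.

\step{Step 1. Centered moments.} By \eqref{close}, $|k|\le\bar k$ and $|\partial_ek(x,y)|\le C\bar k(y-x)e^{-c_1|e-x|}$. Write $\mathrm{osc}_e$ for the largest change caused by changing $\omega_e$ alone. If the block starts at $\mathbf y$, then
$$\mathrm{osc}_eB_j\le C\lambda\bar B_je^{2c'|\bs|-c'|e-(0,y_j)|},\qquad|B_j-\E B_j|\le C\lambda\bar B_je^{2c'|\bs|}.$$
For functions of independent variables, the martingale decomposition gives $|\mathrm{Cov}(F,F')|\le\sum_e\mathrm{osc}_eF\,\mathrm{osc}_eF'$. Apply this with $F=B_j$ and with $F'$ the product of the other centered factors, and optimize over $j\in I$. The summand in \eqref{V} is then at most
\begin{equation}\label{sb}
C\lambda^{|I|}e^{10c'|\bs|}\exp\Big(-\frac{c'}2\max_{j\in I}\min_{i\in I\setminus\{j\}}|y_i-y_j|\Big)\prod_{j=1}^5\bar B_j.
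\end{equation}
Note also that $|y_i-y_j|$ and $|y_i'-y_j'|$ differ by at most $|\bs|$.

\step{Step 2. The case $|I|\ge3$.} Let $\alpha$ consist of one index of $I$ and its nearest neighbor in $I$ at the start of the block. Let $\alpha'$ consist of a third index and its nearest neighbor. Break ties by a fixed rule, and assign the summand to $b=(\alpha,\alpha')$. The last exponential in \eqref{sb} is at most $a_b(\mathbf y)^2\le e^{c'|\bs|}a_b(\mathbf y)a_b(\mathbf y')$. By Lemma \ref{tail}, $W_b$ is dominated by a convolution kernel of mass $C\lambda^3$.

\step{Step 3. The case $I=\alpha$.} Now that exponential equals $a(r)^4\le e^{c'|\bs|}a(r)^2a(r')^2$. The operator $V_\alpha$ commutes with translations of $\bar y$, and by Lemma \ref{tail} the entries of $W(z,\bar\xi)$ are at most $C\lambda^2a(r)a(r')$. The same holds for their derivatives in $z$ and $\bar\xi$, which cost a factor $|\bs|$. For a fixed block, property (2) shows that $\lambda^{-1}(B_j-\E B_j)\to\sum_e\omega_e\partial_eB_j$ uniformly in $\omega$, with derivatives taken at zero disorder. Hence $\lambda^{-2}\mathrm{Cov}(B_i,B_j)\to\sum_e\partial_eB_i\partial_eB_j$. By dominated convergence, $\lambda^{-2}W(1,0)$ converges in Hilbert--Schmidt norm.

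\step{Step 4. The value of $s_0$.} Here all quantities are evaluated at zero disorder. We have $\mu^5\chi s_0=\sum_\ell\nu(\ell)$, where $\nu(\ell)$ is the sum of $\sum_e\partial_eB_1\partial_eB_2B_3B_4B_5$ over $r\in\Z^2$ and over blocks of length $\ell$ starting from $(0,r,0,0,0)$. Let $\Sigma_n$ be the same sum over all five-tuples of skeletons from level $0$ to level $n$. We compute it in two ways. Isolating the block that contains $e$ gives
$$\Sigma_n=\sum_{n_1+\ell+n_2=n}\hat u_{n_1}(0)^5\,\nu(\ell)\,\hat u_{n_2}(0)^5=n\mu^{-10}\sum_\ell\nu(\ell)+o(n).$$
Summing over $r$ first gives $\Sigma_n=\hat u_n(0)^3\sum_{0\le j<n}\sum_id_i(j)^2$. Here $d_i(j)$ is the sum of $\partial_eK_\zeta(0,(n,y))$ over $y$ and over all $e$ of type $i$ and level $j$. The $d_i(j)$ are bounded, and by \eqref{sig2} they tend to $\mu^{-2}\cdot\mu\sigma_i$ as $j\to\infty$ and $n-j\to\infty$. Thus $\Sigma_n=n\mu^{-5}\sigma^2+o(n)$. Comparing the two expressions gives $s_0=\sigma^2/\chi$.
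\end{proof}

We now rescale. Regard all operators as acting on $L^2((\e\Z^2)^5)$, with mass $\e^2$ per site in each copy of $\e\Z^2$. Put
$$z=1-\beta/N,\qquad p=\xi/\e,\qquad\cR=\mu_\lambda^5N^{-1}R,\qquad\cG=\mu_\lambda^5N^{-1}R_0,\qquad A_b=\e^{-1}a_b.$$
Then $\mu_\lambda^{-5}NV=\sum_bA_bW_bA_b$. Grouping the maximal runs of equal pairs in \eqref{born} gives the following formula.

\begin{prop}[Moment formula]\label{mom}
Let $T_b=W_b$ for a couple, and $T_\alpha=W_\alpha(1-A_\alpha\cG A_\alpha W_\alpha)^{-1}$ for a pair. As formal power series in $z$,
\begin{equation}\label{fad}
\cR-\cG=\sum_{j\ge1}\ \sum_{b_1,\dots,b_j}\cG A_{b_1}\,T_{b_1}\,(A_{b_1}\cG A_{b_2})\,T_{b_2}\cdots T_{b_j}\,A_{b_j}\cG,
\end{equation}
where no two consecutive labels are the same pair.
\end{prop}

\section{Limit theorem and uniform bounds for the operators}

We work in the disc $\mathbb D=\{|z|\le1-\beta_0/N\}$, where $\beta_0\ge2$ will be fixed later. In this disc $\mathrm{Re}\,\beta\ge\beta_0$. By \eqref{R0},
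\begin{equation}\label{G}
|\cG|\le\frac C{|\beta|+|p|^2},\qquad\cG=\cG_\infty+O(N^{-1}),\qquad\cG_\infty:=\frac1{\beta+|p|^2/2}.
\end{equation}
We embed each lattice $L^2$ space into its continuum counterpart by extending Fourier transforms by zero. Strong convergence is understood in this sense, along sequences for which $\beta$ converges.

Let $S_\alpha$ be restriction to $\{y_i=y_j\}\subset\R^{10}$, viewed as a function of $\bar y\in\R^8$. With $\bar p=(p_c,p')=\bar\xi/\e$, let $J_\alpha$ be the Fourier multiplier
$$J_\alpha:=\frac{4\pi}{\log(\beta+\mathcal E(\bar p))-\theta},\qquad\mathcal E(\bar p):=\tfrac14|p_c|^2+\tfrac12|p'|^2.$$
Let $P(t)$ be the heat semigroup on $\R^2$. The $h$th moment of SHF$(\theta)$ is given by the delta-Bose semigroup $Q_h(t)$, which is strongly continuous on $L^2(\R^{2h})$. We use its diagram expansion \cite{GQT21}, as recorded in \cite[Section 2.1]{Ts24}, in Laplace-transformed form. For large $\mathrm{Re}\,\beta$,
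\begin{equation}\label{bose}
\int_0^\infty e^{-\beta t}Q_h(t)\otimes P(t)^{\otimes(5-h)}dt=\cG_\infty+\sum_{j\ge1}\ \sum_{\alpha_1,\dots,\alpha_j}\cG_\infty S_{\alpha_1}^*J_{\alpha_1}(S_{\alpha_1}\cG_\infty S^*_{\alpha_2})J_{\alpha_2}\cdots J_{\alpha_j}S_{\alpha_j}\cG_\infty.
\end{equation}
The sum is over pairs in $\{1,\dots,h\}$, with consecutive pairs distinct.

On the lattice, let $S_{\alpha,r}$ be restriction to $\{y_j=y_i+\e r\}$. In the coordinates $(r,\bar y)$, the operator $A_\alpha$ is unitarily identified with the map $g\mapsto(a(r)S_{\alpha,r}g)_r$ into $\ell^2(\Z^2)\otimes L^2((\e\Z^2)^4)$. Let $\Pi$ be the rank-one operator $\langle a,\cdot\rangle a$ on $\ell^2(\Z^2)$.

\begin{lem}\label{switch}
The following bounds hold in $\mathbb D$, with constants independent of $\beta_0$:
\begin{enumerate}
\item $\|A_b\cG\|+\|\cG A_b\|\le C|\beta|^{-1/2}$.
\item $\|A_b\cG g\|+\|A_b\cG^*g\|\le C_g|\beta|^{-1}$ for $g\in C_c^\infty(\R^{10})$.
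\item $\|A_b\cG A_{b'}\|\le C$, unless $b$ and $b'$ are the same pair.
\end{enumerate}
For distinct pairs $\alpha,\alpha'$, we have the strong limits
$$A_\alpha\cG\to a\otimes S_\alpha\cG_\infty,\qquad\cG A_\alpha\to\langle a,\cdot\rangle\otimes\cG_\infty S_\alpha^*,\qquad A_\alpha\cG A_{\alpha'}\to\Pi\otimes S_\alpha\cG_\infty S_{\alpha'}^*.$$
\end{lem}

\begin{proof}
The operator $A_{(\alpha,\alpha')}$ is a contraction times $A_\alpha$, and also a contraction times $A_{\alpha'}$. So it suffices to treat pairs, and distinct pairs in (3). As $a$ is summable, it suffices to treat $S_{\alpha,r}$, with bounds uniform in $r$. In Fourier variables, $S_{\alpha,r}$ multiplies by $e^{i\e p_j\cdot r}$ and integrates over $p_j$ at fixed $\bar p$.

Claim (1) follows from Cauchy--Schwarz and $\int(|\beta|+|p_j|^2)^{-2}dp_j=C/|\beta|$. Claim (2) follows from $|\cG|\le C/|\beta|$ and the rapid decay of the lattice Fourier transform of $g$, which is uniform in $\e$.

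Claim (3) is the inequality of \cite{DFT94}. Choose $l\in\alpha\setminus\alpha'$ and $l'\in\alpha'\setminus\alpha$. Use $(p_l,p_{l'},\varpi)$ as coordinates on the momentum torus. Here $\varpi$ lists the momenta outside $\alpha\cup\alpha'$, together with the total momentum of $\alpha\cup\alpha'$ if the pairs overlap, or the total momenta of $\alpha$ and of $\alpha'$ if they do not. The operator $S_{\alpha,r}\cG S^*_{\alpha',r'}$ preserves $\varpi$. For fixed $\varpi$ it maps functions of $p_l$ to functions of $p_{l'}$, with kernel at most $C/(|p_l|^2+|p_{l'}|^2)$. This kernel is bounded on $L^2(\R^2)$, by Schur's test with the weight $|p|^{-1}$.

It is enough to check the strong limits on bounded functions of compact support in momentum. For these, \eqref{G} bounds the output by $C/(1+|\cdot|^2)$ in the single momentum that is not confined to a compact set. So large momenta contribute arbitrarily little, uniformly in $\e$. On compact sets the kernels converge uniformly.
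\end{proof}

\begin{lem}\label{tmat}
There are lengths $L_\lambda$ satisfying \eqref{L} with the following property. Suppose $N/L_\lambda\to e^\theta$. If $\beta_0$ is large and then $\lambda$ is small, $T_\alpha$ is analytic in $\mathbb D$ and $\|T_\alpha\|\le C/\log\beta_0$, with $C$ independent of $\beta_0$. Moreover $T_\alpha\to s_0^{-2}W_0\Pi W_0\otimes J_\alpha$ strongly.
\end{lem}

\begin{proof}
The fiber of $A_\alpha\cG A_\alpha$ has entries $a(r)\fg(r-r')a(r')$, where
$$\fg(r)=\mu_\lambda^5\chi_\lambda\int_{[-\pi,\pi]^2}e^{i\eta\cdot r}R_0\big(z,(\xi_c-\eta,\eta,\xi')\big)\frac{d\eta}{(2\pi)^2}.$$
Write this fiber as $\fg(0)\Pi+D$. By \eqref{R0}, $|\fg(r)-\fg(0)|\le C|r|$, so $\|D\|\le C$. We split the set of $(z,\bar\xi)$ into two regions.

\step{Step 1. The region $|1-z|+|\bar\xi|>\lambda^3$.} Here \eqref{R0} gives $|\fg(0)|\le C\log(1/\lambda)$. Since $\|W\|\le C\lambda^2$, the Neumann series converges, and the fiber of $T_\alpha$ is $O(\lambda^2)$.

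\step{Step 2. The region $|1-z|+|\bar\xi|\le\lambda^3$.} All errors in this step are uniform over the region as $\lambda\to0$. By dominated convergence, $D=D_0+o(1)$ in norm, where $D_0$ is the real operator obtained at $\lambda=0$ and $(z,\bar\xi)=(1,0)$.

Next consider $\fg(0)$. The integral over $\eta$ of the $O(1)$ term in \eqref{R0} converges to a constant, again by dominated convergence. In the main term, the denominator is
$$N^{-1}(\beta+\mathcal E(\bar p))+\chi_\lambda|\eta-\xi_c/2|^2.$$
Integrating in polar coordinates, we find a real constant $b_0$ such that
\begin{equation}\label{g0}
\fg(0)=\frac1{4\pi}\big(\log N-\log(\beta+\mathcal E(\bar p))\big)+b_0+o(1).
\end{equation}

Put $\tilde W=W(1-DW)^{-1}$ and $s=\langle a,\tilde Wa\rangle$. By Lemma \ref{W}, $\lambda^{-2}\tilde W\to W_0$ and
$$s=s_\lambda+o(\lambda^4),\qquad s_\lambda:=\big\langle a,\big(W(1,0)+W(1,0)D_0W(1,0)\big)a\big\rangle=\lambda^2(s_0+o(1)).$$
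As $s_0>0$, this gives $s^{-1}=s_\lambda^{-1}+o(1)$. Define
\begin{equation}\label{Ldef}
L_\lambda:=\exp\big(4\pi(s_\lambda^{-1}-b_0)\big).
\end{equation}
Then \eqref{L} holds, because $s_0=\sigma^2/\chi$. Combining \eqref{g0} and \eqref{Ldef},
$$s^{-1}-\fg(0)=\frac1{4\pi}\big(\log(\beta+\mathcal E(\bar p))-\theta\big)+o(1).$$
The real part of the logarithm is at least $\log\beta_0$, so this quantity does not vanish when $\beta_0$ is large. The formula for a rank-one perturbation now shows that the inverse defining $T_\alpha$ exists, and that the fiber of $T_\alpha$ equals
$$\tilde W+\frac{\tilde W\Pi\tilde W}{s^2}\Big(\frac1{s^{-1}-\fg(0)}-s\Big).$$
This proves the bound. Since $N^{-1/2}\ll\lambda^3$, every bounded set of $(\beta,\bar p)$ eventually lies in the present region. So the fibers converge pointwise and boundedly, which gives the strong limit.
\end{proof}

\begin{thm}[Limit of the moments]\label{lim}
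Let $\lambda\to0$, $N/L_\lambda\to e^\theta$ and $n/N\to t>0$. For $h\le5$ and $g\in C_c^\infty(\R^{2h})$,
$$\mu_\lambda^h\,\E[K_{0,n}^{\otimes h}]\,g\longrightarrow Q_h(t)g\quad\text{in }L^2,$$
and $\E[K_{0,n}^{\otimes h}]^*g$ stays bounded in $L^2$.
\end{thm}

\begin{proof}
Fix $\beta_0$ large. By Lemmas \ref{W}, \ref{switch} and \ref{tmat}, the series \eqref{fad} converges geometrically and uniformly in $\mathbb D$. Its sum is therefore analytic, with the Taylor coefficients of $\cR-\cG$. For $g\in C_c^\infty(\R^{10})$ we also get
\begin{equation}\label{32}
\|(\cR-\cG)g\|+\|(\cR-\cG)^*g\|\le C_g|\beta|^{-3/2}.
\end{equation}
Terms containing a couple are $O(\lambda^3)$. In every other term, each factor is uniformly bounded and converges strongly. Since $\langle a,W_0\Pi W_0a\rangle=s_0^2$, the limit of that term is the corresponding term of \eqref{bose}.

Cauchy's formula on the circle $\partial\mathbb D$ reads
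$$\mu_\lambda^5\big(M_n-(\E K_{0,n})^{\otimes5}\big)g=\frac1{2\pi i}\oint(1-\beta/N)^{-n-1}(\cR-\cG)g\,d\beta.$$
The factor $(1-\beta/N)^{-n-1}$ is bounded on this circle, and in the variable $\beta$ the circle converges locally to the line $\mathrm{Re}\,\beta=\beta_0$. By \eqref{32} and dominated convergence, the right side tends to the Laplace inversion integral of the sum in \eqref{bose}. Also $\mu_\lambda\E K_{0,n}\to P(t)$ strongly, by Lemma \ref{one}. Hence
$$\mu_\lambda^5M_ng\longrightarrow\big(Q_h(t)\otimes P(t)^{\otimes(5-h)}\big)g.$$
The same formula bounds $M_n^*g$. To finish, take $g$ to be a tensor product and cancel the last $5-h$ factors, whose limits are nonzero.
\end{proof}

\section{Proof of the main results}

For measures $\nu,\nu'$ on $\R^4$ and a function $\varrho\geq0$ on $\R^2$, write
$$(\nu\bullet_\varrho\nu')(F):=\int F(x_1,x_4)\,\varrho(x_2-x_3)\,\nu(dx_1,dx_2)\,\nu'(dx_3,dx_4).$$
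Let $\varrho_\delta=\delta^{-2}\varrho(\cdot/\delta)$, where $\varrho$ is a smooth, even, compactly supported probability density.

\begin{proof}[Proof of Theorems \ref{mr} and \ref{mr2}]
We use Tsai's characterization \cite[Theorem 1.9]{Ts24}. Let $\mathbb T\subset\R$ be dense, and let $(\mathscr Z_{s,t})$ be locally finite random measures on $\R^4$, indexed by $s<t$ in $\mathbb T$. Suppose that:
\begin{enumerate}
\item For $t_0<\dots<t_j$, the measures $\mathscr Z_{t_0,t_1},\dots,\mathscr Z_{t_{j-1},t_j}$ are independent.
\item For $h\le4$ and $f_i,g_i\in L^2(\R^2)$,
$$\E\prod_{i=1}^h\mathscr Z_{s,t}(f_i\otimes g_i)=\Big\langle\bigotimes_if_i,\,Q_h(t-s)\bigotimes_ig_i\Big\rangle.$$
\item For $s<t<t'$, the measure $\mathscr Z_{s,t}\bullet_{\varrho_\delta}\mathscr Z_{t,t'}$ is well defined and converges to $\mathscr Z_{s,t'}$ vaguely in probability as $\delta\to0$.
\end{enumerate}
Then $\mathscr Z$ has the finite-dimensional distributions of SHF$(\theta)$.

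\step{Step 1. Tightness and verification of (1).} Let $\mathbb T$ consist of the rationals and the times in the theorem. By \eqref{first}, the countable family $(Y_{\lfloor Ns\rfloor,\lfloor Nt\rfloor})_{s<t\in\mathbb T}$ is tight for the product of the vague topologies. Let $\mathscr Z$ be a limit point. Since $Y_{m,n}$ depends only on the disorder in $[m,n)$, condition (1) holds.

\step{Step 2. Verification of (2).} We have $Y_{m,n}(f\otimes g)=\langle f,\mu_\lambda K_{m,n}g\rangle$ in $L^2(\e\Z^2)$. Theorem \ref{lim} with $h=5$ and nonnegative test functions gives uniform integrability of all products of at most four such variables. The same theorem with $h\le4$ then gives (2) for test functions in $C_c^\infty$. This identifies the measure $\E\mathscr Z_{s,t}^{\otimes h}$ with the nonnegative kernel of the bounded operator $Q_h(t-s)$. So (2) extends to $L^2$.

\step{Step 3. Verification of (3).} Let $m,n,n'$ be the levels corresponding to $s,t,t'$, and let $f,g\in C_c^\infty(\R^2)$. Splitting at the step that passes level $n$ gives
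$$K_{m,n'}=\sum_{m\le i\le n<j\le n'}K_{m,i}\,k_{i,j}\,K_{j,n'}.$$
The outer factors are independent and nonnegative. By \eqref{close} and \eqref{first}, replacing $k_{i,j}$ by its value at $\lambda=0$ changes $Y_{m,n'}(f\otimes g)$ by $O(\lambda)$ in $L^1$. That value is $f_0(j-i)\Theta_{j-i}$, where $\Theta_{j-i}$ is convolution by a fixed probability distribution on $\Z^2$. Dropping the terms with $j-i>l$ costs $O(e^{-cl})$ in $L^1$.

Fix $n-i$ and $j-n$, and write $\Theta=\Theta_{j-i}$. Let $U_\delta$ be convolution by $\varrho_\delta$ on $\e\Z^2$. By independence,
$$\E\big[\langle f,K_{m,i}(\Theta-U_\delta)K_{j,n'}g\rangle^2\big]=\big\langle\E[K_{m,i}^{\otimes2}]^*f^{\otimes2},\ (\Theta-U_\delta)^{\otimes2}\,\E[K_{j,n'}^{\otimes2}]g^{\otimes2}\big\rangle.$$
After rescaling, $\Theta$ converges strongly to the identity. By Theorem \ref{lim}, the limit superior of the right side is at most
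$$C\big\|(1-\varrho_\delta*)^{\otimes2}Q_2(t'-t)g^{\otimes2}\big\|,$$
which tends to zero with $\delta$.

Next, $\mu_\lambda^2\langle f,K_{m,i}U_\delta K_{j,n'}g\rangle=(Y_{m,i}\bullet_{\varrho_\delta}Y_{j,n'})(f\otimes g)$. By Lemma \ref{shift}, the pairs $(Y_{m,i},Y_{j,n'})$ converge jointly to the same limit $(\mathscr Z_{s,t},\mathscr Z_{t,t'})$, for all fixed $n-i$ and $j-n$. The map $\bullet_{\varrho_\delta}$ is continuous once the two middle variables are cut off to a compact set. The cutoff has a uniformly small cost in $L^1$, because the mean kernels converge to heat kernels. First moments also show that the limiting product is well defined.

Finally, $\sum_{i\le n<j}f_0(j-i)=\mu$. Using Fatou's lemma and letting $l\to\infty$, we obtain
$$\lim_{\delta\to0}\E\big|\mathscr Z_{s,t'}(f\otimes g)-(\mathscr Z_{s,t}\bullet_{\varrho_\delta}\mathscr Z_{t,t'})(f\otimes g)\big|=0.$$
Linear combinations of products $f\otimes g$ determine vague convergence, so (3) holds. Thus the measures $Y_{\lfloor Ns\rfloor,\lfloor Nt\rfloor}$ converge to SHF$(\theta)$ in finite-dimensional distributions.

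\step{Step 4. Return to the two-point function.} Let $F\in C_c(\R^4)$ be nonnegative, and insert \eqref{comp} into \eqref{Z}. On the support of $F$ the transverse displacement is $O(\sqrt N)$, so \eqref{comp} applies. Since $\bar\tau_\lambda=\tau-c_\lambda$ with $c_\lambda=O(\lambda)$, its additive error contributes $o(1)$. We get
$$Z^{\lambda,N}_{s,t}(F)=\frac{\chi_\lambda}{\chi\Psi\mu_\lambda}\sum_{\gamma_L,\gamma_R}\rho_L(\gamma_L)\rho_R(\gamma_R)\,e^{O(\lambda(1+|\gamma_L|+|\gamma_R|))}\,Y_{m+X_1(\gamma_L),\,n-X_1(\gamma_R)}(F_\gamma)+o(1).$$
Here $F_\gamma$ is $F$ composed with a dilation by $\sqrt{\chi_\lambda/\chi}$ and a translation by $O(\e(|\gamma_L|+|\gamma_R|))$, and $Y_{i,j}=0$ for $i>j$.

For fixed pieces, the last factor differs from $Y_{m,n}(F)$ by $o(1)$ in $L^1$, by Lemma \ref{shift} and uniform continuity. Its mean is bounded uniformly in the pieces, by \eqref{first}. The sizes of the pieces have exponential moments, and $\Psi\mu=|\rho_L||\rho_R|$ by Lemma \ref{const}. Dominated convergence therefore gives $Z^{\lambda,N}_{s,t}(F)-Y_{m,n}(F)\to0$ in $L^1$. This proves Theorem \ref{mr}.

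For the Anderson model, $\chi=1/\sinh\tau$ and $\sigma=1/(2\sinh\tau)$. Hence $4\pi\chi/\sigma^2=16\pi\sinh\tau$, which proves Theorem \ref{mr2}.
\end{proof}

\end{document}
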